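\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Kc}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\rest}{\mathbin{\llcorner}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
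\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{A converse to the De Philippis--Rindler theorem for normal currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $1\le k<d$ we determine which spaces of $k$-vectors occur as the $k$-tangent bundle of a measure in $\R^d$: they are the whole space and the arbitrary spaces of $k$-vectors lying in one hyperplane. Any continuous field of spaces of the second kind, with continuously varying hyperplanes, can be prescribed on a compact set of dimension at most $d-1$. As a consequence we find exactly which orientations are needed to decompose normal currents. In particular, all normal $k$-currents in $\R^d$ are superpositions of flat chains with simple orientation if and only if $k=1$ or $k\ge d-2$.
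\end{abstract}

\maketitle

\section{Introduction and main results}

De Philippis and Rindler \cite[Theorem 1.1]{DR} proved that a linear differential constraint restricts the direction of the singular part of a vector measure. For a normal $k$-current $T$ in $\R^d$, their theorem says that the orientation $\vec T=dT/d|T|$ belongs $|T|^s$-almost everywhere to the wave cone
\[
\Kc_k:=\bigcup\big\{\Lambda_kH : H\subset\R^d\text{ linear hyperplane}\big\}.
\]
Every element of $\Lambda_kH$ does orient a normal current supported in $H$. That current, however, is a sum of currents with simple orientation, and the same measure carries all the other elements of $\Lambda_kH$. Such examples do not show which orientations can occur \emph{without} the others.

This finer information is recorded by the \emph{$k$-tangent bundle} of Alberti and Marchese \cite{AM23}. Given a finite positive measure $\mu$ and a point $x$ of its support, $V_k(\mu,x)$ is the linear space of those $v\in\Lambda_k\R^d$ for which some $k$-current $T$ with finite mass and $\partial T=0$ satisfies
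\begin{equation}\label{eq:bundle}
\lim_{r\to0}\frac{|T-v\mu|(B_r(x))}{\mu(B_r(x))}=0 .
\end{equation}
By \cite[Theorem 1.2]{AM23}, a compactly supported current $\tau\mu$ of finite mass is a flat chain if and only if $\tau(x)\in V_k(\mu,x)$ for $\mu$-a.e.\ $x$. The description of flat chains with finite mass thus leads to the following problem.

\begin{question}\label{q:main}
Let $1\le k\le d-1$. Which subspaces of $\Lambda_k\R^d$ occur as $V_k(\mu,x)$? In particular, is $V_k(\mu,x)$ spanned by simple $k$-vectors for $\mu$-a.e.\ $x$?
\end{question}

It follows from \cite{DR} that, almost everywhere, $V_k(\mu,x)$ is either $\Lambda_k\R^d$ or a subspace of some $\Lambda_kH$ (Proposition \ref{prop:necessary}). Our first result shows that there is no other restriction. A field of subspaces is called continuous if the corresponding orthogonal projections are continuous.

\begin{theorem}\label{thm:main}
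Let $1\le k\le d-1$ and let $Q\subset\R^d$ be a closed cube. Let $H(x)\subset\R^d$ be hyperplanes and $W(x)\subset\Lambda_kH(x)$ linear subspaces, both continuous in $x\in Q$, and let $\Pi(x)$ be the orthogonal projection onto $W(x)$. There are a compact set $E\subset Q$ with $\Lc^d(E)=0$ and a probability measure $\mu$ on $E$ such that:
\begin{enumerate}[label=\alph*)]
\item\label{it:cycle} for every $v\in\Lambda_k\R^d$, the measure $(\Pi v)\mu$ is the singular part of a normal current without boundary supported in $Q$;
\item\label{it:rigid} every flat $k$-chain $T$ with finite mass satisfies $\vec T(x)\in W(x)$ for $|T|$-a.e.\ $x\in E$;
\item\label{it:bundle} for $\mu$-a.e.\ $x$ we have $V_k(\mu,x)=W(x)$, and $V_j(\mu,x)=\Lambda_jH(x)$ for $1\le j<k$.
\end{enumerate}
Moreover, given a nondecreasing gauge $\gamma$ with $\gamma(r)=o(r^{d-1})$ as $r\to0$, one can arrange that $\Hc^\gamma(E)=0$.
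\end{theorem}

Taking $H$ and $W$ constant, we obtain the answer to Question \ref{q:main}.

\begin{corollary}\label{cor:classification}
Let $1\le k\le d-1$ and let $W\subset\Lambda_k\R^d$ be a linear subspace. There is a nonzero finite measure $\mu$ on $\R^d$ with $V_k(\mu,\cdot)=W$ $\mu$-a.e.\ if and only if $W=\Lambda_k\R^d$ or $W\subset\Lambda_kH$ for some hyperplane $H$.
\end{corollary}

\begin{remark}[Size of $E$]
For $k\ge2$ the gauge $r^{d-1}$ cannot be allowed. Indeed $V_1(\mu,x)$ has dimension $d-1$, while by \cite[Theorem 1.3]{ADHR} the polar of a divergence-free matrix-valued measure has rank at most $d-2$ almost everywhere on any $\Hc^{d-1}$-null set.
\end{remark}

Our second result concerns decompositions. We say that $T$ is a \emph{superposition} of currents $T_a$, indexed by a measure space $(A,\lambda)$, if $\int|T_a|(\R^d)\,d\lambda(a)<\infty$ and $T(F)=\int T_a(F)\,d\lambda(a)$ for all Borel sets $F$. Cancellations are allowed. A current $T$ is \emph{oriented in} a set $\Cc$ if $\vec T\in\Cc$ $|T|$-almost everywhere.

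\begin{theorem}\label{thm:decomposition}
Let $1\le k\le d-1$ and let $\Cc\subset\Lambda_k\R^d$ be a nonempty set, stable under multiplication by real numbers. The following are equivalent:
\begin{enumerate}[label=\roman*)]
\item\label{it:cone} $\Kc_k\subset\Cc$;
\item\label{it:sum} every normal $k$-current in $\R^d$ is a finite sum of normal currents oriented in $\Cc$;
\item\label{it:super} every compactly supported normal $k$-current without boundary is a superposition of flat chains with finite mass oriented in $\Cc$.
\end{enumerate}
\end{theorem}

The case of most interest is the cone of simple $k$-vectors, in which the pieces are required to have tangent $k$-planes.

\begin{corollary}\label{cor:simple}
Let $1\le k\le d-1$. Every normal $k$-current in $\R^d$ is a superposition of flat chains with finite mass and simple orientation if and only if $k=1$ or $k\ge d-2$.
\end{corollary}

The decomposition problem goes back to Morgan \cite[Problem 3.8]{Problems}, who asked whether normal currents are superpositions of integral currents without loss of mass. For $k=1$ decompositions into curves are provided by Smirnov \cite{Smirnov}. In general non-involutive distributions give an obstruction, as Zworski \cite{Zworski} observed. Schioppa \cite{Schioppa} then found, for $k\ge2$, a normal $k$-current in $\R^{k+2}$ with purely $2$-unrectifiable support, so that rectifiable pieces do not suffice even if cancellations are allowed. His currents have simple orientation. Corollary \ref{cor:simple} shows that simple pieces always suffice in $\R^{k+2}$, and no longer do in $\R^{k+3}$. Outside Euclidean space, non-simple normal currents on purely $2$-unrectifiable Carnot groups were found by Williams \cite{Williams}.

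The bundle $V_1$ is the decomposability bundle of \cite{AM16}. The bundles $V_k$ are used in \cite{ABM} to study closability of Jacobian-type operators, and they enter the recent construction of non-flat metric currents in \cite{Nonflat}. The work closest to Theorem \ref{thm:main} is \cite[Section 4]{AM23}. It reports an example announced by M\'ath\'e of a measure in $\R^3$ with $\dim V_1=2$ and $V_2=\{0\}$, and deduces from it, by taking a product, that $V_2$ need not be the exterior square of a subspace. We recover those two identities as the case $d=3$, $k=2$, $W=\{0\}$. We are not aware of an example in the literature in which $V_k$ is not spanned by simple vectors.

The main tool is an invariance property of directionally convex functions of two variables, one standing for an $L^1$ cycle and the other for an $L^\infty$ closed form (Proposition \ref{prop:invariance}). The passage from an $L^1$ problem to a one-homogeneous envelope, and the analysis of the latter by repeated blow-ups, are ideas of Kirchheim and Kristensen \cite{KK}, who used them to prove Ornstein-type non-inequalities. What we add is the bounded, non-homogeneous variable and an induction on its degree which uses up only one dimension at each step.

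Section \ref{sec:notation} contains the notation and the necessary condition. The invariance property is proved in Section \ref{sec:invariance} and converted into a construction on a cube in Section \ref{sec:cube}. Theorems \ref{thm:main} and \ref{thm:decomposition} are proved in Sections \ref{sec:main} and \ref{sec:decomposition}.

\section{Notation and the necessary condition}\label{sec:notation}

In the table, $V$ is a finite-dimensional Euclidean space.

\begin{center}
\begin{tabular}{lp{0.74\textwidth}}
\multicolumn{2}{c}{\textbf{Algebra}}\\[3pt]
$\Lambda_jV$, $\Lambda^jV$ & $j$-vectors and $j$-covectors, with Euclidean norms and $\Lambda_0V=\Lambda^0V=\R$;\\
$e_I$ & standard basis of $\Lambda_j\R^d$, indexed by the sets $I\subset\{1,\dots,d\}$ with $|I|=j$;\\
$\iota_\alpha v$ & contraction, $\pair{\iota_\alpha v}{\beta}=\pair{v}{\alpha\wedge\beta}$; it is zero if $\deg\alpha>\deg v$;\\
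list & an element $X=(X_1,\dots,X_N)$ of a product $\Xc=\Lambda_{k_1}V\times\dots\times\Lambda_{k_N}V$.\\[6pt]
\multicolumn{2}{c}{\textbf{Currents}}\\[3pt]
$\mu^a$, $\mu^s$ & absolutely continuous and singular parts of $\mu$ with respect to $\Lc^d$;\\
$\dive T$ & $\sum_i\iota_{dx_i}\partial_iT$, which equals $-\partial T$;\\
$j$-cycle & a finite $\Lambda_j\R^d$-valued measure $T$ with $\partial T=0$;\\
cube & a closed cube with sides parallel to the axes; $|Q|$ is the volume of $Q$.
\end{tabular}
\end{center}

Operations on lists are performed entry by entry, and $\alpha$ \emph{annihilates} $X$ if $\iota_\alpha X=0$. For $\xi\in\Lambda^1V$ and $u\in V$ we have
\begin{equation}\label{eq:algebra}
\iota_{\alpha\wedge\beta}=\iota_\beta\iota_\alpha,\qquad
\iota_\xi(u\wedge v)=\xi(u)v-u\wedge\iota_\xi v .
\end{equation}
If $\xi\ne0$, a $j$-vector is annihilated by $\xi$ exactly when it belongs to $\Lambda_j(\ker\xi)$, and $\xi\wedge\beta=0$ exactly when $\beta=\xi\wedge\alpha$ for some $\alpha$.

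A current is normal if it and its boundary are finite measures. About flat chains with finite mass we only use that they are limits in mass of normal currents \cite[4.1.17]{Federer}. We need the following case of \cite[Theorem 1.1]{DR}, obtained by applying that theorem to the pair $(T,\partial T)$.

\begin{theorem}[De Philippis--Rindler]\label{thm:DR}
Let $T$ be a finite list of normal currents of positive dimensions in $\R^d$, regarded as a single vector measure. For $|T|^s$-a.e.\ $x$, the list $\frac{dT}{d|T|}(x)$ is annihilated by a nonzero $1$-covector.
\end{theorem}

The next lemma is a variant of facts in \cite{AM16,AM23}.

\begin{lemma}\label{lem:span}
Let $\mu$ be a finite measure and $1\le j\le d-1$. For every $j$-cycle $T$ we have $\frac{dT}{d\mu}(x)\in V_j(\mu,x)$ for $\mu$-a.e.\ $x$. There is a sequence of $j$-cycles $T_n$ such that $V_j(\mu,x)=\spn\{\frac{dT_n}{d\mu}(x)\}_n$ for $\mu$-a.e.\ $x$.
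\end{lemma}

\begin{proof}
The first statement follows from the Besicovitch differentiation theorem. Since $L^1(\mu)$ is separable, we can choose cycles $T_n$ whose densities $\tau_n$ are dense among the densities of all $j$-cycles. Let $\pi(x)$ be the orthogonal projection onto $(\spn\{\tau_n(x)\}_n)^\perp$. Then $\pi$ is Borel, and $\pi\tau=0$ $\mu$-a.e.\ for the density $\tau$ of any cycle. Let $x$ be a $\mu$-Lebesgue point of $\pi$ and let $v,T$ satisfy \eqref{eq:bundle}. With $\tau=dT/d\mu$,
\[
\int_{B_r(x)}|\pi v|\,d\mu=\int_{B_r(x)}|\pi(v-\tau)|\,d\mu\le|T-v\mu|(B_r(x))=o\big(\mu(B_r(x))\big).
\]
Hence $\pi(x)v=0$.
\end{proof}

\begin{proposition}\label{prop:necessary}
Let $\mu$ be a finite measure. For $\mu^a$-a.e.\ $x$ we have $V_j(\mu,x)=\Lambda_j\R^d$ for $1\le j\le d-1$. For $\mu^s$-a.e.\ $x$ there is a hyperplane $H$ such that $V_j(\mu,x)\subset\Lambda_jH$ for $1\le j\le d-1$.
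\end{proposition}

\begin{proof}
If $l\notin I$ and $\chi\in C_c^\infty(\R^d)$ equals $1$ on an open ball, then $\dive(\chi\, x_l\,e_l\wedge e_I)$ is a smooth cycle equal to $e_I$ on that ball. Together with Lemma \ref{lem:span}, this proves the first claim.

For the second, let $T^n$ be the list made of the first $n$ cycles given by Lemma \ref{lem:span} in each dimension $j$. On the set where $dT^n/d\mu\neq0$, this density is a positive multiple of $dT^n/d|T^n|$ and $\mu^s\ll|T^n|^s$. By Theorem \ref{thm:DR}, for $\mu^s$-a.e.\ $x$ the unit $1$-covectors annihilating $\frac{dT^n}{d\mu}(x)$ form a nonempty compact set. These sets decrease with $n$, so they have a common element $\xi$. Take $H=\ker\xi$.
\end{proof}

\section{An invariance property of directionally convex functions}\label{sec:invariance}

Throughout this section $1\le k<\dim V$, the space $\Xc$ consists of lists with degrees $0\le k_l\le k$, and $B\subset\Lambda^kV$ is open and convex. The directions in which a list of cycles and a closed form can oscillate together are
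\[
\Dc:=\big\{(Y,\beta)\in\Xc\times\Lambda^kV:\ \iota_\xi Y=0\text{ and }\xi\wedge\beta=0\text{ for some }\xi\in\Lambda^1V\setminus\{0\}\big\}.
\]

\begin{definition}
A function $\Phi\colon\Xc\times B\to\R$ is \emph{admissible} if $\Phi(tX,\omega)=t\Phi(X,\omega)$ for all $t>0$ and $\Phi$ is convex on every segment of $\Xc\times B$ parallel to an element of $\Dc$.
\end{definition}

Since $1\le k<\dim V$, the cone $\Dc$ contains the monomial basis of $\Xc\times\Lambda^kV$. An admissible function is therefore separately convex, hence locally Lipschitz \cite[Theorem 2.31]{Dacorogna}. By homogeneity, $\Phi(0,\omega)=0$, and for each compact $K\subset B$ there is $L$ such that
\begin{equation}\label{eq:lip}
|\Phi(X,\omega)-\Phi(X',\omega)|\le L|X-X'|\qquad\text{for all }X,X'\in\Xc,\ \omega\in K .
\end{equation}

\begin{proposition}\label{prop:invariance}
Let $\Phi$ be admissible. Assume that $X\in\Xc$ is annihilated by a nonzero $1$-covector $\xi$ and by $\sigma\in\Lambda^kV$. Then
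\[
\Phi(X,\omega+\sigma)=\Phi(X,\omega)\qquad\text{whenever }\omega,\ \omega+\sigma\in B .
\]
\end{proposition}

The proof uses three lemmas. The first treats $\sigma=\xi\wedge\alpha$, and reflects the possibility of concentrating $X$ on thin plates parallel to $\ker\xi$. In the second we tilt the plates and linearize. This gives an admissible function on $\ker\xi$, of one degree less, which remembers the derivative of $\Phi$ in $\omega$. The third writes $\sigma$ in a form to which the inductive hypothesis can be applied.

\begin{lemma}\label{lem:plates}
Let $\Phi$ be admissible, $\xi\neq0$, $\iota_\xi X=0$ and $\alpha\in\Lambda^{k-1}V$. Then $\Phi(X,\omega+\xi\wedge\alpha)=\Phi(X,\omega)$ whenever both sides are defined.
\end{lemma}

\begin{proof}
Let $f(s):=\Phi(X,\omega+s\,\xi\wedge\alpha)$, defined on an open interval $J\supset[0,1]$. Every pair $(aX,b\,\xi\wedge\alpha)$ belongs to $\Dc$, so $(t,s)\mapsto tf(s)$ is convex on $[0,\infty)\times J$. The point $(1,s)$ is the midpoint of $(2,s')$ and $(0,2s-s')$. Hence $f(s)\le f(s')$ whenever $s,s',2s-s'\in J$. Near any point of $J$ the roles of $s$ and $s'$ can be exchanged, so $f$ is locally constant.
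\end{proof}

Suppose now that $k\ge2$, $|\xi|=1$ and $\iota_\xi X=0$. Let $H=\ker\xi$ and let $\nu$ be the unit normal to $H$ with $\xi(\nu)=1$. We regard covectors on $H$ as covectors on $V$ by means of the orthogonal projection, and we set
\[
\Yc:=\prod_{l:\,k_l\ge1}\Lambda_{k_l-1}H .
\]
For $\eta\in\Lambda^1H$ we have $\iota_\eta X\in\Yc$, after dropping the entries with $k_l=0$. For $Y\in\Yc$ we have $\nu\wedge Y\in\Xc$, after filling those entries with zeros.

\begin{lemma}\label{lem:blowup}
In this setting, let $\Phi$ be admissible and assume that $D_\omega\Phi$ exists and is continuous on $\Xc\times B$. Let $\omega_0\in B$ and $v:=D_\omega\Phi(X,\omega_0)\in\Lambda_kV$. There are an open ball $B'\subset\Lambda^{k-1}H$ centered at $0$, an admissible function $\Psi\colon\Yc\times B'\to\R$ and a linear function $c\colon\Lambda^1H\to\R$ such that
\begin{equation}\label{eq:equivariance}
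\Psi(Y+\iota_\eta X,\alpha)=\Psi(Y,\alpha)+c(\eta)+\pair{v}{\eta\wedge\alpha}
\qquad\text{for all }Y\in\Yc,\ \eta\in\Lambda^1H,\ \alpha\in B'.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: blow-up at $X$.} Choose $B'$ with $\omega_0+\xi\wedge\overline{B'}\subset B$, and define
\[
\Psi_0(Y,\alpha):=\limsup_{t\downarrow0}\frac{\Phi(X+t\,\nu\wedge Y,\ \omega_0+\xi\wedge\alpha)-\Phi(X,\omega_0)}{t}.
\]
The quotients vanish at $Y=0$ by Lemma \ref{lem:plates}, and they are $L$-Lipschitz in $Y$ by \eqref{eq:lip}. Thus $\Psi_0$ is finite, and it is $L$-Lipschitz and positively one-homogeneous in $Y$.

If $\zeta\in\Lambda^1H\setminus\{0\}$ satisfies $\iota_\zeta Y'=0$ and $\zeta\wedge\alpha'=0$, then $\iota_\zeta(\nu\wedge Y')=0$ and $\zeta\wedge\xi\wedge\alpha'=0$. So each quotient is convex in the direction $(Y',\alpha')$. An upper limit of convex functions is convex, and therefore $\Psi_0$ is admissible.

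\smallskip\noindent
\textbf{Step 2: tilting.} Let $\eta\in\Lambda^1H$ and $X_t:=X+t\,\nu\wedge\iota_\eta X$. By \eqref{eq:algebra},
\[
\iota_\xi X_t=t\,\iota_\eta X,\qquad\iota_\eta X_t=\iota_\eta X ,
\]
so the nonzero covector $\xi-t\eta$ annihilates $X_t$. For $\alpha\in B'$ and small $t$, Lemma \ref{lem:plates} and the continuity of $D_\omega\Phi$ give
\[
\Phi(X_t,\omega_0+\xi\wedge\alpha)=\Phi(X_t,\omega_0+t\,\eta\wedge\alpha)=\Phi(X_t,\omega_0)+t\pair{v}{\eta\wedge\alpha}+o(t).
\]
Consequently the following identity holds for $j=0$:
\begin{equation}\label{eq:tilt}
\Psi_j(\iota_\eta X,\alpha)=\Psi_j(\iota_\eta X,0)+\pair{v}{\eta\wedge\alpha}\qquad\text{for all }\eta\in\Lambda^1H,\ \alpha\in B'.
\end{equation}

\smallskip\noindent
\textbf{Step 3: further blow-ups.} Let $\theta_1,\dots,\theta_m$ be a basis of $\Lambda^1H$ and $G_j:=\iota_{\theta_j}X$. For $j=1,\dots,m$ set
\[
\Psi_j(Y,\alpha):=\limsup_{t\to+\infty}\big[\Psi_{j-1}(Y+tG_j,\alpha)-t\,\Psi_{j-1}(G_j,\alpha)\big],
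\qquad c_j:=\Psi_{j-1}(G_j,0).
\]
We check by induction that $\Psi_j$ is admissible, is $L$-Lipschitz in $Y$, satisfies \eqref{eq:tilt}, and obeys
\begin{equation}\label{eq:partial}
\Psi_j(Y+sG_i,\alpha)=\Psi_j(Y,\alpha)+s\big(c_i+\pair{v}{\theta_i\wedge\alpha}\big)\qquad\text{for }1\le i\le j,\ s\in\R .
\end{equation}
The bracket vanishes at $Y=0$ and is $L$-Lipschitz in $Y$, so the same is true of $\Psi_j$. Homogeneity follows by rescaling $t$. By \eqref{eq:tilt} for $\Psi_{j-1}$, the subtracted term equals $t(c_j+\pair{v}{\theta_j\wedge\alpha})$. It is affine in $\alpha$, so directional convexity is preserved.

The values of the bracket at $(\iota_\eta X,\alpha)$ and at $(\iota_\eta X,0)$ differ by
\[
\pair{v}{(\eta+t\theta_j)\wedge\alpha}-t\pair{v}{\theta_j\wedge\alpha}=\pair{v}{\eta\wedge\alpha},
\]
which proves \eqref{eq:tilt} for $\Psi_j$. Identity \eqref{eq:partial} is inherited from $\Psi_{j-1}$ when $i<j$, and follows from the substitution $t\mapsto t+s$ when $i=j$. Finally, take $\Psi=\Psi_m$ and $c(\theta_i)=c_i$.
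\end{proof}

\begin{lemma}\label{lem:isotropic}
Let $k\ge2$ and $\sigma\in\Lambda^kH\setminus\{0\}$. There are $r\ge1$, nonzero $\eta_1,\dots,\eta_r\in\Lambda^1H$, covectors $\alpha_1,\dots,\alpha_r\in\Lambda^{k-1}H$ and vectors $P_1,\dots,P_r\in\Lambda_{k-1}H$ such that
\[
\sigma=\sum_{i=1}^r\eta_i\wedge\alpha_i,\qquad\iota_{\eta_i}P_j=0,\qquad\pair{P_j}{\alpha_i}=\delta_{ij}\qquad\text{for all }i,j.
\]
\end{lemma}

\begin{proof}
Let $U\subset H$ be maximal among the subspaces on which $\sigma$ vanishes. Then $U\ne H$. Let $u_1,\dots,u_r$ be a basis of a complement of $U$, and let $\eta_i$ vanish on $U$ and satisfy $\eta_i(u_j)=\delta_{ij}$. Since $\sigma$ vanishes on $U$, we can write $\sigma=\sum_i\eta_i\wedge\alpha_i$. For $u=\sum_ia_iu_i\neq0$ and $P\in\Lambda_{k-1}U$, \eqref{eq:algebra} gives
\[
\pair{u\wedge P}{\sigma}=\sum_ia_i\pair{P}{\alpha_i}.
\]
If this were zero for every $P$, then $\sigma$ would vanish on $U+\R u$, against maximality. So the $\alpha_i$ are linearly independent functionals on $\Lambda_{k-1}U$. Choose $P_j\in\Lambda_{k-1}U$ dual to them.
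\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:invariance}]
We argue by induction on $k$, for all $V$, $\Xc$, $B$ and $\Phi$ at once. If $k=1$ and $\sigma\ne0$, we apply Lemma \ref{lem:plates} with $\sigma$ in place of $\xi$.

Let $k\ge2$, and normalize $|\xi|=1$. Mollifying $\Phi$ in $\omega$ with a nonnegative kernel gives admissible functions which converge pointwise to $\Phi$, their second variable ranging in convex open sets that exhaust $B$. We may thus assume that $D_\omega\Phi$ exists and is continuous. It is then enough to fix $\omega_0\in B$ and to show that $v=D_\omega\Phi(X,\omega_0)$ satisfies $\pair{v}{\sigma}=0$.

Write $\sigma=\sigma'+\xi\wedge\sigma''$ with $\sigma'\in\Lambda^kH$. The second summand annihilates $X$, and $\pair{v}{\xi\wedge\sigma''}=0$ by Lemma \ref{lem:plates}. So we may assume that $\sigma\in\Lambda^kH\setminus\{0\}$.

Take $\Psi$ from Lemma \ref{lem:blowup} and $\eta_i,\alpha_i,P_i$ from Lemma \ref{lem:isotropic}. Define $Y\in\Yc$ by
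\[
Y_l:=\sum_{j=1}^r\pair{X_l}{\eta_j\wedge\alpha_j}P_j\quad\text{if }k_l=k,
\qquad Y_l:=0\quad\text{if }1\le k_l<k .
\]
For every $i$ we have
\begin{equation}\label{eq:Y}
\iota_{\eta_i}Y=0,\qquad\iota_{\alpha_i}Y=\iota_{\alpha_i}\iota_{\eta_i}X .
\end{equation}
Indeed, in the second identity both sides have $l$-th entry $\pair{X_l}{\eta_i\wedge\alpha_i}$ if $k_l=k$, and zero if $k_l<k$.

Since $1\le k-1<\dim H$, the inductive hypothesis applies to $\Psi$. By \eqref{eq:Y}, the list $Y-\iota_{\eta_i}X$ is annihilated by $\eta_i$ and by $\alpha_i$. Hence $\Psi(Y-\iota_{\eta_i}X,\cdot)$ is constant in the direction $\alpha_i$, and \eqref{eq:equivariance} yields
\begin{equation}\label{eq:side}
\Psi(Y,\beta+s\alpha_i)-\Psi(Y,\beta)=s\pair{v}{\eta_i\wedge\alpha_i}\qquad\text{whenever }\beta,\ \beta+s\alpha_i\in B'.
\end{equation}
Put $\alpha:=\sum_i\alpha_i$. Summing the second identity in \eqref{eq:Y} gives $\iota_\alpha Y=\iota_\sigma X=0$. As $\eta_1$ annihilates $Y$, the inductive hypothesis also shows that $\Psi(Y,\cdot)$ is constant in the direction $\alpha$. For small $s>0$, we add the identities \eqref{eq:side} with $\beta=s(\alpha_1+\dots+\alpha_{i-1})$ and find
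\[
0=\Psi(Y,s\alpha)-\Psi(Y,0)=s\sum_i\pair{v}{\eta_i\wedge\alpha_i}=s\pair{v}{\sigma}.\qedhere
\]
\end{proof}

\section{The construction on a cube}\label{sec:cube}

From now on $V=\R^d$ and $1\le k\le d-1$, and $\Xc$ is as in Section \ref{sec:invariance}. A \emph{potential} on a cube $Q$ is a pair $P=(S,\varphi)$ of smooth maps, compactly supported in the interior of $Q$, with values in $\prod_l\Lambda_{k_l+1}\R^d$ and in $\Lambda^{k-1}\R^d$ respectively. We write
\[
\Bc P:=(\dive S,\,d\varphi)\colon Q\to\Xc\times\Lambda^k\R^d .
\]
A \emph{step density} on $Q$ is a function $\rho=\sum_ia_i\mathbf 1_{Q_i}$ with $\int\rho=|Q|$, where $a_i>0$ and the $Q_i$ are finitely many disjoint cubes in the interior of $Q$.

The next proposition moves a constant list $X$, up to a boundary and a small error, onto a set where a bounded exact form with small primitive is close to a given $\sigma$.

\begin{proposition}\label{prop:cube}
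Let $X\in\Xc$, with $|X|\ge1$, be annihilated by a nonzero $1$-covector. Let $Q$ be a cube and $0<\eps<1$. There are a potential $(S,\varphi)$ and a step density $\rho$ on $Q$ with
\begin{equation}\label{eq:cube}
\int_Q|X+\dive S-\rho X|\le\eps|Q| .
\end{equation}
In addition we can impose either one of the following conditions.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item\label{it:form} Given $\sigma\in\Lambda^k\R^d$ with $|\sigma|\le1$ and $\iota_\sigma X=0$, we have $|\varphi|\le\eps$ and $|d\varphi|\le2$ on $Q$, and $|d\varphi-\sigma|\le\eps$ on $\{\rho>0\}$.
\item\label{it:thin} Given a gauge $\gamma(r)=o(r^{d-1})$, there is $\delta\le\eps$ such that $\{\rho>0\}$ is covered by $M$ sets of diameter at most $\delta$, with $M\gamma(\delta)\le\eps$.
\end{enumerate}
\end{proposition}

We need a version of the classical fact that quasiconvex envelopes are rank-one convex, see \cite{Dacorogna}. Because of the pointwise constraint on $d\varphi$, we give the proof. Let $Q_0=[-\frac12,\frac12]^d$, $B=\{\omega\in\Lambda^k\R^d:|\omega|<2\}$ and $Z=\Xc\times B$. A potential $P$ on $Q_0$ is a \emph{competitor} for $z\in Z$ if $z+\Bc P$ takes values in $Z$.

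\begin{lemma}\label{lem:envelope}
Let $g\colon Z\to[0,\infty)$ be continuous and positively one-homogeneous in the first variable. Then the following function is admissible:
\[
\Phi(z):=\inf\Big\{\int_{Q_0}g(z+\Bc P):\ P\text{ is a competitor for }z\Big\}.
\]
\end{lemma}

\begin{proof}
Clearly $0\le\Phi\le g$, and homogeneity follows by multiplying $S$ by a constant. For fixed $P$, the range of $\Bc P$ is compact. Hence $P$ is a competitor for an open set of points $z$, on which its cost is continuous. So $\Phi$ is upper semicontinuous, and in particular Borel.

\smallskip\noindent
\textbf{Step 1.} We claim that every competitor $P$ for $z$ satisfies
\begin{equation}\label{eq:qc}
\Phi(z)\le\int_{Q_0}\Phi(z+\Bc P).
\end{equation}
Let $w=z+\Bc P$ and $\kappa>0$. For each Lebesgue point $x$ of $\Phi\circ w$ in the interior of $Q_0$, choose a competitor $P_x$ for $w(x)$ with cost less than $\Phi(w(x))+\kappa$. Set $P_{x,r}(y):=rP_x((y-x)/r)$. By continuity of $w$ and $g$, for all small $r$ the cube $C=x+rQ_0$ lies in the interior of $Q_0$, the map $w+\Bc P_{x,r}$ sends $C$ into $Z$, and
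\[
\int_Cg(w+\Bc P_{x,r})\le\int_C\Phi\circ w+2\kappa|C| .
\]
By Vitali's theorem, finitely many disjoint such cubes cover $Q_0$ up to a set of measure at most $\kappa$. Adding the corresponding $P_{x,r}$ to $P$ gives a competitor for $z$ whose cost is at most $\int_{Q_0}\Phi\circ w+2\kappa+\kappa\max g\circ w$. This proves \eqref{eq:qc}.

\smallskip\noindent
\textbf{Step 2.} Let $p=(Y,\xi\wedge\alpha)\in\Dc$, with $\xi\neq0$ and $\iota_\xi Y=0$. Let $a<0<b$ and $\lambda\in(0,1)$ satisfy $\lambda a+(1-\lambda)b=0$ and $z+ap,\,z+bp\in Z$. Choose a vector $\nu$ with $\xi(\nu)=1$, a smooth $1$-periodic function $h$ with $a\le h'\le b$, and a smooth cut-off $0\le\chi\le1$ supported in the interior of $Q_0$. Put
\[
P_j(x):=j^{-1}\chi(x)\,h(j\xi(x))\,(\nu\wedge Y,\alpha).
\]
By \eqref{eq:algebra}, $\Bc P_j=\chi\,h'(j\xi)\,p+O(1/j)$, and the error vanishes on $\{\chi=1\}$. For large $j$ the values of $z+\Bc P_j$ lie in a fixed compact neighborhood in $Z$ of the segment $[z+ap,z+bp]$. Let $C_0$ be the maximum of $g$ there. Applying \eqref{eq:qc} and letting $j\to\infty$, we obtain
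\[
\Phi(z)\le\int_0^1\Phi(z+h'(t)p)\,dt+C_0\,\Lc^d(Q_0\cap\{\chi\ne1\}).
\]
Now let $\{\chi=1\}$ exhaust $Q_0$. Let also $h$ run through mollified sawtooth functions, so that $h'$ equals $a$ and $b$ on subsets of $[0,1]$ whose measures tend to $\lambda$ and $1-\lambda$. In the limit, $\Phi(z)\le\lambda\Phi(z+ap)+(1-\lambda)\Phi(z+bp)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cube}]
\textbf{Step 1: passing to a step density.} Suppose we have $S$, an open set $O$ in the interior of $Q$ and an integrable function $\rho_1\ge0$ vanishing outside $O$, such that
\begin{equation}\label{eq:half}
\int_Q|X+\dive S-\rho_1X|<\frac\eps2|Q| .
\end{equation}
Approximating in $L^1$, we may assume that $\rho_1$ is a positive combination of indicators of finitely many disjoint cubes in $O$. Since $\int\dive S=0$, \eqref{eq:half} gives $|X|\,\big||Q|-\int\rho_1\big|<\frac\eps2|Q|$. In particular $\int\rho_1>0$. The step density $\rho=|Q|\rho_1/\int\rho_1$ satisfies $\int|\rho-\rho_1||X|<\frac\eps2|Q|$. Hence \eqref{eq:cube} holds, with $\{\rho>0\}\subset O$.

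\smallskip\noindent
\textbf{Step 2: condition \ref{it:form}.} Let $\Phi$ be given by Lemma \ref{lem:envelope} for
\[
g(Y,\omega):=\dist\big(Y,[0,\infty)X\big)+|Y|\,|\omega-\sigma| .
\]
We have $\Phi(X,\sigma)=g(X,\sigma)=0$, so $\Phi(X,0)=0$ by Proposition \ref{prop:invariance}. Choose a competitor for $(X,0)$ with cost less than $\eps^2/2$. Divide $Q$ into small equal cubes, and place in each a copy of this competitor, rescaled as in the proof of \eqref{eq:qc}. We get a potential $(S,\varphi)$ on $Q$ such that, with $Y:=X+\dive S$,
\[
|\varphi|\le\eps,\qquad|d\varphi|<2,\qquad\int_Qg(Y,d\varphi)<\frac{\eps^2}{2}|Q| .
\]
Let $O$ be the set of interior points of $Q$ where $|d\varphi-\sigma|<\eps$. For $x\in O$, let $\rho_1(x)X$ be the point of $[0,\infty)X$ nearest to $Y(x)$, and set $\rho_1=0$ elsewhere. Then $|Y-\rho_1X|\le g(Y,d\varphi)/\eps$ almost everywhere in $Q$. So \eqref{eq:half} holds, and Step 1 applies.

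\smallskip\noindent
\textbf{Step 3: condition \ref{it:thin}.} Let $\iota_\xi X=0$, $|\xi|=|\nu|=\xi(\nu)=1$ and $0<\delta<\frac12$. Let $h$ be smooth and $1$-periodic, with $h(0)=0$, such that $1+h'$ is nonnegative and vanishes outside $\Z+(-\delta,\delta)$. Then $|h|\le1$. For a smooth cut-off $0\le\chi\le1$ supported in the interior of $Q$, set
\[
S:=j^{-1}\chi\,h(j\xi)\,\nu\wedge X,\qquad\varphi:=0,\qquad\rho_1:=\chi\,\big(1+h'(j\xi)\big).
\]
Then $|X+\dive S-\rho_1X|\le(1-\chi+j^{-1}|\nabla\chi|)|X|$. We can therefore fix $\chi$ and $j$ so that \eqref{eq:half} holds for every $\delta$. Let $O$ be the set of interior points of $Q$ with $\dist(j\xi(x),\Z)<\delta$. It lies in the $\delta$-neighborhood of a fixed finite union of hyperplanes. So it is covered by at most $C\delta^{1-d}$ sets of diameter at most $\delta$, with $C$ independent of $\delta$. Choose $\delta\le\eps$ with $C\delta^{1-d}\gamma(\delta)\le\eps$ and apply Step 1.
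\end{proof}

\section{Prescribing the tangent bundle}\label{sec:main}

We prove Theorem \ref{thm:main} by iterating Proposition \ref{prop:cube}. The errors in \eqref{eq:cube} are summable and are left in the absolutely continuous parts of the cycles. The forms $\varphi$ exclude all orientations outside $W(x)$. They play for $k$-currents the role that the width functions of Alberti, Cs\"ornyei and Preiss play for $k=1$, see \cite{AM16}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Replacing $\gamma(r)$ by $\gamma(r)+r^d$, we may assume that $\Hc^\gamma$-null sets are Lebesgue null. Let $\Pi_k=\Pi$, and for $0\le j<k$ let $\Pi_j(x)$ be the orthogonal projection of $\Lambda_j\R^d$ onto $\Lambda_jH(x)$. Define a continuous field of lists $X$ and, for $|I|=k$, continuous $k$-forms $\sigma_I$ by
\[
X(x):=\big(\Pi_{|J|}(x)e_J\big)_{|J|\le k},\qquad\pair{v}{\sigma_I(x)}:=\big(v-\Pi(x)v\big)\cdot e_I .
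\]
The entry of degree zero equals $1$, so $|X|\ge1$. The list $X(x)$ is annihilated by a $1$-covector with kernel $H(x)$ and by every $\sigma_I(x)$. Moreover $|\sigma_I|\le1$, and $W(x)$ is the common kernel of the $\sigma_I(x)$.

\smallskip\noindent
\textbf{Step 1: definition of $E$ and $\mu$.} Fix a sequence $(t_n)_{n\ge1}$ in the finite set $\{I:|I|=k\}\cup\{*\}$ which takes every value infinitely often. We construct probability densities $\rho_n$, each a positive combination of indicators of finitely many disjoint cubes, such that the sets $E_n=\{\rho_n>0\}$ decrease. We start from $\rho_0=\mathbf 1_Q/|Q|$.

Given $\rho_{n-1}$, subdivide the cubes of $E_{n-1}$ into a total of $m_n$ non-overlapping cubes $C$, on each of which $X$ and all the $\sigma_I$ oscillate by at most $2^{-n}$. Let $x_C$ be the center of $C$ and $a_C$ the value of $\rho_{n-1}$ on $C$. Apply Proposition \ref{prop:cube} on $C$ to the list $X(x_C)$, with $\eps=2^{-n}/m_n$. If $t_n=I$, impose \ref{it:form} with $\sigma=\sigma_I(x_C)$. If $t_n=*$, impose \ref{it:thin}. Call the outcome $S_C,\varphi_C,\rho_C$, and put
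\[
\rho_n:=\sum_Ca_C\rho_C,\qquad S_n:=\sum_Ca_CS_C,\qquad\varphi_n:=\sum_C\varphi_C,
\qquad R_n:=\rho_nX-\rho_{n-1}X-\dive S_n .
\]
Almost everywhere on $C$ we have
\[
R_n=a_C\big[\rho_CX(x_C)-X(x_C)-\dive S_C\big]+a_C(\rho_C-1)\big(X-X(x_C)\big).
\]
Since $\sum_Ca_C|C|=1$, it follows from \eqref{eq:cube} that
\begin{equation}\label{eq:errors}
\|R_n\|_{L^1}\le3\cdot2^{-n}.
\end{equation}

Let $E:=\bigcap_nE_n$, and let $\mu$ be a weak-$*$ limit of a subsequence of $\rho_n\Lc^d$. The sets $E_n$ are compact and decreasing, so $\mu$ is a probability measure on $E$. When $t_n=*$, the set $E_n$ has a cover by sets of diameter at most $2^{-n}$ whose $\gamma$-sum is at most $2^{-n}$. Hence $\Hc^\gamma(E)=0$ and $\Lc^d(E)=0$.

\smallskip\noindent
\textbf{Step 2: proof of \ref{it:cycle}.} For every $n$,
\[
\rho_nX-\rho_0X-\sum_{l\le n}R_l=\dive\sum_{l\le n}S_l .
\]
By \eqref{eq:errors}, along our subsequence the left-hand side converges weakly-$*$ to $X\mu-f\Lc^d$, where $f=\rho_0X+\sum_lR_l\in L^1(Q)$. Since $\dive\dive=0$, for $1\le|J|\le k$ the entry
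\begin{equation}\label{eq:cycles}
T_J:=(\Pi_{|J|}e_J)\,\mu-f_J\Lc^d
\end{equation}
is a cycle supported in $Q$. Its singular part is $(\Pi_{|J|}e_J)\mu$. Statement \ref{it:cycle} follows by linearity.

\smallskip\noindent
\textbf{Step 3: proof of \ref{it:rigid}.} Fix $I$ and let $n\to\infty$ through the indices with $t_n=I$. We have $|\varphi_n|\le2^{-n}$ and $|d\varphi_n|\le2$ everywhere. Furthermore $|d\varphi_n-\sigma_I|\le2^{1-n}$ on $E_n$, and $d\varphi_n=0$ outside $E_{n-1}$. Thus $d\varphi_n\to\mathbf 1_E\sigma_I$ boundedly at every point of $\R^d$. If $T$ is a normal $k$-current and $\psi\in C_c^\infty(\R^d)$, dominated convergence gives
\[
\int_E\psi\,\pair{\vec T}{\sigma_I}\,d|T|=\lim_nT(\psi\,d\varphi_n)
=\lim_n\big[\partial T(\psi\varphi_n)-T(d\psi\wedge\varphi_n)\big]=0 .
\]
In other words,
\begin{equation}\label{eq:vanishing}
\pair{T}{\sigma_I}\rest E=0\qquad\text{for every }I\text{ with }|I|=k.
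\end{equation}
This condition is stable under convergence in mass, so it holds for all flat chains with finite mass. It is equivalent to \ref{it:rigid}.

\smallskip\noindent
\textbf{Step 4: proof of \ref{it:bundle}.} By \eqref{eq:cycles} and Lemma \ref{lem:span}, for $1\le j\le k$ and $\mu$-a.e.\ $x$ the space $V_j(\mu,x)$ contains the range of $\Pi_j(x)$. By \eqref{eq:vanishing}, the density with respect to $\mu$ of any $k$-cycle belongs to $W(x)$ almost everywhere. Lemma \ref{lem:span} then gives $V_k(\mu,x)=W(x)$.

If $k\ge2$, we apply Proposition \ref{prop:necessary} to the singular measure $\mu$. The hyperplane it provides contains $V_1(\mu,x)\supset H(x)$, so it equals $H(x)$. Hence $V_j(\mu,x)=\Lambda_jH(x)$ for $1\le j<k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classification}]
Necessity follows from Proposition \ref{prop:necessary}, which also shows that Lebesgue measure on a cube realizes $\Lambda_k\R^d$. The remaining spaces are realized by Theorem \ref{thm:main}.
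\end{proof}

\section{Decompositions and further observations}\label{sec:decomposition}

To handle absolutely continuous parts we use a theorem of De Masi and Gasparetto \cite[Corollary 1.6]{DG}, rewritten for currents by Hodge duality; see also \cite[Proposition 3.3]{AM23}. It states that, if $1\le k\le d-1$ and $f\in L^1(\R^d,\Lambda_k\R^d)$, there is a finite $(d-1)$-rectifiable $\Lambda_k\R^d$-valued measure $R$ with $\partial(f\Lc^d+R)=0$.

\begin{proof}[Proof of Theorem \ref{thm:decomposition}]
\textbf{\ref{it:cone} implies \ref{it:sum}.} Let $T$ be normal, with absolutely continuous part $\sum_If_Ie_I\Lc^d$. For each $I$ choose a singular measure $R_I$ such that $Z_I:=f_Ie_I\Lc^d+R_I$ is a cycle. The absolutely continuous part of $Z_I$ has orientation $\pm e_I\in\Kc_k$, and its singular part is oriented in $\Kc_k$ by Theorem \ref{thm:DR}. The remainder $T-\sum_IZ_I$ is normal and singular, so it is oriented in $\Kc_k$ as well.

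\smallskip\noindent
\textbf{\ref{it:sum} implies \ref{it:super}.} Multiply the summands by a smooth compactly supported function which equals $1$ on the support of $T$. We obtain finitely many compactly supported normal currents, hence flat chains, which are oriented in $\Cc$ and add up to $T$.

\smallskip\noindent
\textbf{\ref{it:super} implies \ref{it:cone}.} Suppose that $\tau\in\Lambda_kH\setminus\Cc$ for some hyperplane $H$. Then $\tau\ne0$ and $\R\tau\cap\Cc=\{0\}$. Apply Theorem \ref{thm:main} with $W=\R\tau$. By \ref{it:cycle}, there is a compactly supported cycle $T$ with $T(E)=\tau$. By \ref{it:rigid}, every flat chain $T'$ with finite mass which is oriented in $\Cc$ satisfies $|T'|(E)=0$. So $T$ is not a superposition of such chains.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:simple}]
If $k\in\{1,d-2,d-1\}$, every $k$-vector of a $(d-1)$-dimensional space is simple. If $2\le k\le d-3$, then $(e_1\wedge e_2+e_3\wedge e_4)\wedge e_5\wedge\dots\wedge e_{k+2}$ belongs to $\Kc_k$ and is not simple. Apply Theorem \ref{thm:decomposition} to the cone of simple $k$-vectors. In the first case, a partition of unity makes the summands compactly supported.
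\end{proof}

\begin{example}
Let $d=5$, $k=2$, $H=\R^4\times\{0\}$ and $\tau=e_1\wedge e_2+e_3\wedge e_4$. We obtain a compact set $E$ of Hausdorff dimension $4$ and a $2$-cycle with singular part $\tau\mu$, where $\mu(E)=1$. Every normal $2$-current has orientation $\pm\tau/|\tau|$ almost everywhere on $E$, although $V_1(\mu,\cdot)=H$. By Corollary \ref{cor:simple}, five is the lowest dimension in which decomposition into simple pieces fails.
\end{example}

\begin{example}
For $2\le k\le d-1$ and $W=\{0\}$, we have $V_{k-1}(\mu,\cdot)=\Lambda_{k-1}H$, while no flat $k$-chain with finite mass charges $E$. More generally, the spaces $V_1,\dots,V_{k-1}$ in Theorem \ref{thm:main} are the same for every choice of $W$. So the lower bundles do not determine $V_k$.
\end{example}

\begin{remark}
Theorem \ref{thm:main} does not prescribe the bundles $V_j$ with $j>k$, and we do not classify the sequences $(V_1,\dots,V_{d-1})$ that occur in a given $\R^d$. The assumption that no entry of $X$ has degree larger than that of $\sigma$ is needed in \eqref{eq:Y}.
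\end{remark}

\end{document}
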